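\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title{Moduli of Prym-Tyurin varieties of fixed exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Hodge generic family of $g$-dimensional Prym-Tyurin
varieties of exponent $m$ has at most $3g+c(m)$ moduli, where $c(m)$
does not depend on $g$. Up to an additive constant, no construction of
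fixed exponent therefore yields a larger Hodge generic family than the
Jacobians or the classical Prym varieties.
\end{abstract}

\maketitle

\section{Introduction}

We determine, up to an additive constant, the number of moduli of
Hodge generic Prym-Tyurin varieties of a given exponent. A principally
polarized abelian variety $(A,\Theta)$ is a Prym-Tyurin variety of
exponent $m$ if it embeds in the Jacobian of a curve in such a way
that the canonical polarization restricts to $m\Theta$. Take the
Zariski closure of the locus of these varieties in $\cA_g$. Let
$d(g,m)$ be the largest dimension of an irreducible component which is
Hodge generic, i.e., not contained in a proper special subvariety of
$\cA_g$. We show that for all $g\geq 2$ and $m\geq 1$
$$
3g-3\;\leq\; d(g,m)\;\leq\; 3g+c(m),
$$
where $c(m)$ is an explicit polynomial in $m$; see Theorem \ref{main}
and Corollary \ref{maincor}. The lower bound comes from Jacobians. The
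upper bound assumes nothing about the curve, about a covering, or
about the correspondence which defines $A$.

For $m=1$ and $m=2$ the number of moduli is known from the
Matsusaka-Ran criterion and the classification of Welters \cite{We}.
Families of higher exponent have been built from Weyl groups
\cite{Ka}, graphs \cite{Sa} and Hecke algebras \cite{CLRR}, and one of
them dominates $\cA_6$ \cite{ADFIO}. Debarre's bound for the genus of
a curve in terms of its degree \cite{De} shows that $d(g,m)$ is at
most linear in $g$, with a slope that grows with $m$. Engel and
Schreieder \cite{ES}, building on \cite{EGS}, prove that the exponent
needed to fill all of $\cA_g$ is at least exponential in $g$. Our
result says that the slope is $3$ for every exponent.

The proof is by induction on $g$. Using the Ax-Schanuel theorem and a
formula of Ekedahl and van der Geer, we degenerate $A$ to a
$\mathbb{C}^*$-extension of a variety $B$ which is again Hodge
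generic; see section \ref{boundary}. Either the exponent drops, or a
multiple of the extension class lies on the difference surface of the
limit curve; see section \ref{limits}. In the second case the step
costs at most three parameters, provided that the moduli of the curve
inside the abelian variety are included in the count. In sections
\ref{differences} and \ref{uniform} we bound these extra moduli, and
the cost of the first case, independently of $g$.\\

\noindent\textbf{Conventions and notations.} We work over
$\mathbb{C}$. Abelian varieties called $A$ or $B$ are principally
polarized. We write $\theta$ for the class of the polarization,
$\gamma_A=\theta^{g-1}/(g-1)!$ for the minimal class, and $P_b$ for the
line bundle in ${\rm Pic}^0(B)$ given by $b\in B$. In the proofs
$\cA_g$ carries a level structure of level $\geq 3$. Chow groups have
rational coefficients. A subset of a variety has dimension at most $d$
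if it lies in a countable union of subvarieties of dimension at most
$d$.

\section{Hodge generic subvarieties}\label{generic}

We first introduce three invariants of the curves on an abelian
variety. Then we relate Hodge genericity of a subvariety of $\cA_g$ to
its tangent spaces. Throughout, $g\geq 2$.

\begin{definition}
An {\it $m$-curve} on $A$ is an integral curve of class $m\gamma_A$.
Let $\cC(A,m)$ be the open subset of the Chow variety formed by the
$m$-curves. We let $\mu(A)$ be the least $m$ for which it is
non-empty, and put
$$
\phi(A,m)=\dim\cC(A,m)-\dim A,\qquad
\rho(A,m)=\dim\bigcup_{C\in\cC(A,m)}(C-C).
$$
For an irreducible subvariety $Z\subset\cA_g$, the values at a very
general point are denoted by $\mu(Z)$, $\phi(Z,m)$ and $\rho(Z,m)$.
\end{definition}

We call $A$ {\it Hodge generic} if its Hodge group is
${\rm Sp}(H^1(A,\QQ))$. An irreducible subvariety of $\cA_g$ is Hodge
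generic if and only if its very general point is. A Hodge generic $A$
of dimension $g$ has the following properties (cf.\ \cite{BL},
chapter 17).
\begin{itemize}
\item[1)] $A$ is simple, and every Hodge class on a power of $A$ is
invariant under the symplectic group.
\item[2)] The class of an irreducible subvariety $Y$ of dimension $r$
is a positive integral multiple of $\theta^{g-r}/(g-r)!$. Hence
$\theta^r\cdot Y\geq g!/(g-r)!\geq(g/e)^r$.
\item[3)] $\dim(Y+Y')=\min(g,\dim Y+\dim Y')$ for irreducible
$Y,Y'\subset A$. This follows from 2) by taking Pontryagin products.
\end{itemize}
By Welters' criterion (\cite{BL}, 12.2.2), a Prym-Tyurin variety of
exponent $m$ carries an effective cycle of class $m\gamma_A$. The
existence of such a cycle is a Zariski closed condition on $A$, since
the relative Chow variety is proper. If $A$ is Hodge generic, it
implies $\mu(A)\leq m$ by 2).

\begin{example}\label{lower}
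Every curve $C$ of genus $g$ has a covering $C'\rightarrow C$ of degree
$m$ with a point of total ramification. It makes $J(C)$ a Prym-Tyurin
variety of exponent $m$ for $C'$ (\cite{BL}, 11.4.3 and 12.3.1). Hence
$d(g,m)\geq 3g-3$. In the same way, the Prym variety of an \'etale
double covering is a Prym-Tyurin variety of every even exponent. For
$g\geq 5$ the Prym locus has dimension $3g$ and its closure contains
the Jacobians \cite{Be}. So $d(g,m)\geq 3g$ if $m$ is even and
$g\geq5$.
\end{example}

Let $Z\subset\cA_g$ be irreducible, let $A$ be a general point of $Z$
and put $V=H^0(A,\Omega^1_A)$. The tangent space $T_AZ$ consists of
symmetric bilinear forms $\xi$ on $V$. For $k\leq g$ and general
$\omega_1,\ldots,\omega_k\in V$ we define $t_k(Z)$ as the rank of
$$
T_AZ\longrightarrow (V^*)^k,\qquad
\xi\mapsto\bigl(\xi(\omega_1,\cdot\,),\ldots,\xi(\omega_k,\cdot\,)\bigr).
$$
By symmetry $t_k(Z)\leq kg-\binom k2$.

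Lift a small smooth open piece of $Z$ to a submanifold $\tilde Z$ of
the Siegel space. The spaces $V_\tau$, $\tau\in\tilde Z$, are then
Lagrangian subspaces of a fixed symplectic space $H$. Consider the map
$$
\pi_k:\{(\tau,W)\,|\,\tau\in\tilde Z,\ W\subset V_\tau,\ \dim W=k\}
\longrightarrow{\rm IG}(k,H)
$$
to the isotropic Grassmannian. The kernel of its differential is the
space of tangent vectors $\xi$ with $\xi(W,\cdot\,)=0$. So on a dense
open set its fibers are manifolds of dimension $\dim Z-t_k(Z)$. The
next lemma applies the Ax-Schanuel theorem in the manner of \cite{ACZ}
and \cite{GMST}.

\begin{lemma}\label{ax}
If $Z$ is Hodge generic, then
$t_k(Z)=\min\bigl(\dim Z,\,kg-\binom k2\bigr)$.
\end{lemma}

\proof Theorem 1.1 of \cite{MPT} gives the following. Let $L$ be an
algebraic subvariety of the Siegel space and $U$ a component of its
intersection with the preimage of $Z$. If
$\dim U>\dim Z-{\rm codim}\,L$, then $U$ maps into a proper weakly
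special subvariety of $\cA_g$.

Choose $(\tau,W)$ in the above open set with $\tau$ Hodge generic. The
variety $L=\{\tau'\,|\,W\subset V_{\tau'}\}$ has codimension
$kg-\binom k2$. If the assertion fails, the fiber of $\pi_k$ through
$(\tau,W)$ lies in a component $U$ as above, with $\dim U>0$. But the
symplectic group is simple, so the only weakly special subvariety of
positive dimension through a Hodge generic point is $\cA_g$.\qed

\begin{lemma}\label{converse}
(1) If $t_2(Z)=2g-1$, then $Z$ is Hodge generic.

\noindent(2) If $t_1(Z)=g$ and $t_2(Z)\geq 2g-1-\delta$, then a very
general $A\in Z$ is isogenous to a product of at most $\delta+1$
simple abelian varieties, no two of which are isogenous.
\end{lemma}

\proof (1) The generic rank of $\pi_2$ is
$2(g-2)+2g-1=\dim{\rm IG}(2,H)$. Hence the planes contained in some
$V_\tau$ are Zariski dense in ${\rm IG}(2,H)$. Let $G$ be the generic
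Hodge group along $\tilde Z$. As a representation of ${\rm Sp}(H)$,
the space ${\rm End}({\rm Sym}^2H)$ is the sum of one trivial summand
and the irreducible representations $H_\nu\subset H^{\otimes|\nu|}$
with $\nu=(4),(3,1),(2,2),(2),(1,1)$. A $G$-invariant vector
$v\in H_\nu$ has type $(p,p)$ at every $\tau\in\tilde Z$, so it is
orthogonal to $V_\tau^{\otimes|\nu|}$. By density it is orthogonal to
$W^{\otimes|\nu|}$ for every isotropic plane $W$. As $\nu$ has at most
two parts, these spaces contain the orbit of a highest weight vector.
Thus $v=0$. Since $G$ is reductive, it follows that
$\mathfrak{sp}(H)={\rm Sym}^2H$ is irreducible under $G$. The Lie
algebra of $G$ is a non-zero submodule, so $G={\rm Sp}(H)$.

(2) Let $\dagger$ be the Rosati involution. The endomorphisms of $A$
deform along $Z$, so
$\xi(\alpha^*\omega,\omega')=\xi(\omega,\alpha^{\dagger*}\omega')$ for
$\alpha\in{\rm End}_\QQ(A)$ and $\xi\in T_AZ$. If
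$\alpha^\dagger=-\alpha\neq0$, then $\xi(\omega,\alpha^*\omega)=0$,
contrary to $t_1(Z)=g$. Hence $\dagger$ is trivial and
${\rm End}_\QQ(A)$ is commutative, which means that no simple factor
is repeated. The idempotents $\epsilon_1,\ldots,\epsilon_r$ of the
simple factors give $r$ independent relations
$\xi(\omega_1,\epsilon_i^*\omega_2)=\xi(\omega_2,\epsilon_i^*\omega_1)$.
Therefore $t_2(Z)\leq2g-r$.\qed

\section{A boundary divisor}\label{boundary}

By \cite{GMST}, a Hodge generic subvariety of $\cA_g$ of dimension at
least $g$ is not compact. For larger subvarieties we shall find a
degeneration of torus rank one, with control over its abelian part. We
assume $g\geq3$ and put $n=g-1$.

Let $\overline{\cA}_g$ be a smooth projective toroidal
compactification with boundary $\Delta$, and let $\lambda_i$ be the
Chern classes of its Hodge bundle. Let $\cA_g'$ be the open set where
the torus rank is at most one, and $\Delta'=\Delta\cap\cA'_g$. A point
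of $\Delta'$ determines a variety $B\in\cA_n$ and an extension class
$b\in B$, and it is determined by $(B,b)$ up to finitely many choices.
We need three known facts.
\begin{itemize}
\item[a)] In the Chow ring of $\cA_g'$ we have $\lambda_g=c\Delta^g$
for some $c\in\QQ$. Indeed, by the main theorem of \cite{EG},
$\lambda_g$ is a multiple of the locus $\{b=0\}\subset\Delta'$. The
normal bundle of $\Delta'$ is a non-zero multiple of $b^*\theta$,
where $\theta$ is symmetric and trivial along the zero section
(\cite{Mu2}, \S1). Finally, the zero section has class $\theta^n/n!$
by \cite{DM}. We shall also use from \cite{DM} that the $(r+1)$-st
power of such a symmetric rigidified divisor class vanishes on an
abelian scheme of relative dimension $r$.
\item[b)] Suppose a subvariety of $\overline{\cA}_g$ has generic torus
rank $r$. On a suitable alteration the semi-abelian scheme contains a
split torus of rank $r$ (\cite{FC}, I.2.9). There the $\lambda_i$ are
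the Chern classes of the Hodge bundle of the quotient. In particular
$\lambda_i=0$ for $i>g-r$.
\item[c)] Consider a semi-abelian scheme over a smooth projective
variety $Y$ which is a principally polarized abelian scheme outside a
normal crossing divisor. Then products of Chern forms of the Hodge
metric are integrable, and as currents they represent the
corresponding products of the $\lambda_i$ (\cite{Ko}, Theorem 5.20;
see also \cite{Mu1}).
\end{itemize}

\begin{lemma}\label{chern}
(1) In the situation of c), let $Z$ be the closure of the image of $Y$
in the moduli space. If $\lambda_{p_1}\cdots\lambda_{p_k}\neq0$ in
$H^*(Y,\QQ)$, then $t_l(Z)\geq p_1+\cdots+p_l$ for all $l\leq k$.

\noindent(2) Let $Z\subset\cA_g$ be irreducible with
$t_l(Z)=p_1+\cdots+p_l$ for $l<k$ and
$t_k(Z)\geq p:=p_1+\cdots+p_k$. If $L$ is ample on $\overline{\cA}_g$,
then $\lambda_{p_1}\cdots\lambda_{p_k}L^{\dim Z-p}\cdot\overline Z>0$.
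\end{lemma}

\proof For $v,\omega\in V$ let $\tau(v,\omega)$ be the cotangent
vector $\xi\mapsto\xi(v,\omega)$. In an orthonormal basis $(v_a)$ of
$V$, the curvature matrix of the Hodge bundle is
$R_{aa'}=\sum_c\tau(v_a,v_c)\wedge\overline{\tau(v_{a'},v_c)}$, up to
a positive factor. For a set $I$ of indices put
$\psi_{I,\omega}=\bigwedge_{a\in I}\tau(v_a,\omega)$. If the
coordinates $z_c$ of $\omega$ are independent standard complex
Gaussian variables, then the mean of
$z_{c_1}\cdots z_{c_q}\bar z_{d_1}\cdots\bar z_{d_q}$ is the number of
permutations carrying $(c_i)$ to $(d_i)$. Expanding, we see that the
principal minor $\det R_I$ is, up to the usual sign, the mean of
$\psi_{I,\omega}\wedge\overline{\psi_{I,\omega}}$.

Consequently the product of the Chern forms of degrees
$p_1,\ldots,p_k$ is a positive multiple of the mean over
$\omega_1,\ldots,\omega_k$ of
$$
\sum_{|I_l|=p_l}\sqrt{-1}^{\,p^2}\,\psi\wedge\overline\psi,\qquad
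\psi=\psi_{I_1,\omega_1}\wedge\cdots\wedge\psi_{I_k,\omega_k}.
$$
This form is non-negative. It is non-zero on a tangent space exactly
when, for some choice of the $\omega_l$ and $I_l$, the vectors
$\tau(v_a,\omega_l)$ with $a\in I_l$ are independent on that space.
Both assertions now follow from c).\qed

\begin{proposition}\label{divisor}
Let $Z\subset\cA_g$ be Hodge generic with $\dim Z\geq3g-3-\delta$,
where $0\leq\delta\leq g-2$. Then $\overline Z\cap\Delta'$ has a
component $D$, of dimension $\dim Z-1$, such that:
\begin{itemize}
\item[i)] for very general $(B,b)\in D$ the group $\ZZ b$ is Zariski
dense in $B$;
\item[ii)] the closure $Z'$ of the image of $D$ in $\cA_n$ satisfies
$t_1(Z')=n$ and $t_2(Z')\geq2n-1-\delta$.
\end{itemize}
In particular, if $\delta=0$, then $Z'$ is Hodge generic.
\end{proposition}

\proof Put $\alpha=\lambda_{g-2-\delta}L^{\dim Z-3g+3+\delta}$ with $L$
ample. Lemmas \ref{ax} and \ref{chern}(2) give
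$\lambda_g\lambda_{g-1}\alpha\cdot\overline Z>0$. By a), the class
$\lambda_g-c\Delta^g$ is supported where the torus rank is at least
two, so by b) it is killed by $\lambda_{g-1}$. Hence
$\Delta^g\lambda_{g-1}\alpha\cdot\overline Z\neq0$, and some component
$\overline D$ of $\overline Z\cap\Delta$ satisfies
\begin{equation}\label{number}
\Delta^n\lambda_n\alpha\cdot\overline D\neq0.
\end{equation}
By b) the set $D=\overline D\cap\Delta'$ is non-empty. On a smooth
alteration $Y$ of $\overline D$ we have
$\lambda_n\lambda_{n-1-\delta}\neq0$. So ii) follows from b) and Lemma
\ref{chern}(1).

Suppose i) fails. After enlarging the alteration, a non-zero multiple
of $b$ is a section of a proper abelian subscheme over the preimage
$Y'\subset Y$ of $D$. By a) we get $(b^*\theta)^n=0$, and thus
$\Delta^n=0$, in the Chow ring of $Y'$. So the class $\Delta^n$ on $Y$
is supported where the torus rank is at least two. Then
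$\Delta^n\lambda_n=0$ on $Y$, contrary to \eqref{number}. The last
assertion is Lemma \ref{converse}(1).\qed

\section{Limits of curves}\label{limits}

Let $Z\subset\cA_g$ be Hodge generic and let $(B,b)$ be any point of
$\overline Z\cap\Delta'$. Choose a smooth pointed curve $(S,0)$ mapping
to $\overline Z\cap\cA_g'$, such that $0$ goes to $(B,b)$ and the image
contains a very general point of $Z$. We describe what happens to the
$m$-curves on the fibers $A_t$ as $t\rightarrow0$. We shall freely
shrink $S$ and replace it by finite coverings.\\

\noindent\textbf{The degenerate fiber.} Let $\cX\rightarrow S$ be
Mumford's flat projective family (\cite{Mu2}, \S1). Over a small disc
with coordinate $t$ we have $\cX=\tilde\cX/\langle\sigma\rangle$, where
$\tilde\cX$ maps to a smooth family of abelian varieties $B_t$ with a
section $b(t)$, and $(B_0,b(0))=(B,b)$. For $t\neq0$ the fiber
$\tilde X_t$ is the complement of the zero section in $P_{b(t)}$. The
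fiber $\tilde X_0$ is an infinite chain of copies of the
$\mathbb{P}^1$-bundle $\mathbb{P}=\mathbb{P}(\cO_B\oplus P_b)$, and
$\mathbb{P}$ is the normalization of $X_0$. The automorphism $\sigma$
covers translation by $\pm b(t)$. The tautological section $s$ of the
pull-back of $P_{b(t)}$ is meromorphic on $\tilde\cX$, and $\sigma$
multiplies it by $t^\ell$ times a unit, for some $\ell>0$.

Let $\zeta\in H_1(A_t,\ZZ)$ be the class of a circle in the fiber
$\mathbb{C}^*$. Over the disc, $H^1(\cX,\QQ)$ is the annihilator of
$\zeta$ in $H^1(A_t,\QQ)$. It maps onto
$H^1(\mathbb{P},\QQ)=H^1(B,\QQ)$, and this map preserves the
alternating forms given by the polarizations.

Take an algebraic family of $m$-curves on the fibers $A_t$, $t\neq0$.
After a base change, their normalizations $C_t$ extend to a regular
semistable model with a map to $\cX$, whose central fiber $C_0$ has
smooth components. Pull this model back to $\tilde\cX$ and let
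$\tilde C_0$ be the new central fiber. The image $\Gamma$ of
$\tilde C_0$ in $B$ will be called a {\it limit of $m$-curves}.

\begin{lemma}\label{limit}
For every limit $\Gamma$ of $m$-curves there are non-constant maps
$u_i:C_i\rightarrow B$, $i=1,\ldots,r$, from smooth connected curves,
such that:
\begin{itemize}
\item[i)] $\Gamma_0=\bigcup u_i(C_i)$ is connected,
$\Gamma=\Gamma_0+\ZZ b$ and $\sum u_{i*}[C_i]=m\gamma_B$;
\item[ii)] each $u_i^*P_b$ has a non-zero meromorphic section with at
most $m$ zeros, counted with multiplicity;
\item[iii)] $kb\in\sum_i\bigl(u_i(C_i)-u_i(C_i)\bigr)$ for some integer
$k\geq1$.
\end{itemize}
\end{lemma}

\proof Lift a spanning tree of the dual graph of $C_0$ to $\tilde C_0$,
and let the $C_i$ be those of the lifted components which are not
contracted in $B$. For $a,a'\in H^1(\cX,\QQ)$ the degree of
$a\wedge a'$ on $C_t$ is $m\langle a,a'\rangle$ for $t\neq0$, hence
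also for $t=0$. This gives i).

Let $C_v$ run through all components of $\tilde C_0$. The divisor of
$s$ has the form $\sum h_vC_v$, with $h_{\sigma v}=h_v+\ell$. The
restriction $s_v$ of $t^{-h_v}s$ to $C_v$ is a meromorphic section of
the pull-back of $P_b$. It has order $h_w-h_v$ at a node joining $C_v$
to $C_w$, and no other zeros or poles. We claim that for real
$c\notin\ZZ$
\begin{equation}\label{flow}
\sum(h_w-h_v)=m,
\end{equation}
where the sum is over the nodes with $h_v<c<h_w$.

Define a function on $\tilde C_t$ which equals $h_v$ on the part
coming from $C_v$ and is linear along the necks. It descends to a map
$C_t\rightarrow\mathbb{R}/\ell\ZZ$, which represents the pull-back of
the class $\eta\in H^1(A_t,\ZZ)$ of the covering
$\tilde X_t\rightarrow A_t$. Since the polarization is principal, the
level set over $c$ has class $\eta\cap m\gamma_{A_t}=\pm m\zeta$ in
$A_t$. This level set consists of the vanishing circles of the nodes
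in \eqref{flow}. Near such a node $xy=t$ we have
$s=t^{h_v}x^{h_w-h_v}$ up to a unit. So the circle has class
$\pm(h_w-h_v)\zeta$, with the same sign for all nodes. This proves the
claim, and $c=h_v+\frac12$ gives ii).

By \eqref{flow} some node has $h_v<h_w$. Then $s_w$ has a pole, and
therefore also a zero. Continuing, we get an infinite chain of
adjacent components with increasing $h$. It contains a piece
$C_{v_0},\ldots,C_{v_l}$ with $v_l=\sigma^kv_0$, $k\geq1$, in which
$v_1,\ldots,v_l$ are distinct modulo $\sigma$. Extend this piece
periodically. On each of $C_{v_1},\ldots,C_{v_l}$ take the difference
in $B$ between the points where the chain leaves and enters. These
differences add up to $\pm kb$, which proves iii).\qed\\

Given a quotient $q:B\rightarrow B_1$ of dimension $n_1$, choose a
symplectic basis $(a_i)$ of $q^*H^1(B_1,\QQ)$. Let
$\theta_1=\sum_{i\leq n_1}a_i\wedge a_{n_1+i}$ be the corresponding
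summand of $\theta$. It is the pull-back of an ample rational class on
$B_1$, and $\theta_1\cdot\gamma_B=n_1$.

\begin{lemma}\label{special}
Suppose that for very general $A\in Z$ the set of
$(x_1,\ldots,x_j)\in A^j$ such that $0,x_1,\ldots,x_j$ lie on an
$m$-curve has dimension at least $d$, where $d\leq n_1$. Then the set
of all $(q(y_1),\ldots,q(y_j))$ such that $0,y_1,\ldots,y_j$ lie on a
limit of $m$-curves contains a $d$-dimensional subvariety of $B_1^j$.
\end{lemma}

\proof In the $j$-fold fiber product of $\cX$ over $S$, choose an
irreducible subvariety $\mathcal{Y}$, flat of relative dimension $d$,
whose general point is a tuple as in the hypothesis. Lift the $a_i$ to
$H^1(\cX,\QQ)$. This extends $\theta_1$ to a class on $\cX$ over the
disc. Let $\alpha$ be the sum of its pull-backs from the $j$ factors.

For Hodge generic $A_t$ the class of $Y_t$ is invariant under
${\rm Sp}(H^1(A_t,\mathbb{R}))$, and this group is transitive on
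symplectic $2n_1$-frames. So in computing $\alpha^d\cdot Y_t$ we may
replace $\theta_1$ by $\sqrt{-1}\sum\omega_i\wedge\bar\omega_i$, where
$(\omega_i)$ is an orthonormal basis of any subspace
$W\subset H^0(A_t,\Omega^1)$ of dimension $n_1$. As $d\leq n_1$, we can
choose $W$ such that $W^j$ spans the cotangent space of $Y_t$ at a
smooth point. Hence $\alpha^d\cdot Y_t>0$, and so
$\alpha^d\cdot Y_0>0$. It follows that some $d$-dimensional subvariety
of $\mathbb{P}\times\cdots\times\mathbb{P}$ lying over $Y_0$ has a
$d$-dimensional image in $B_1^j$.

Every point of $Y_0$ is the limit, along an algebraic curve, of tuples
which lie with $0$ on an $m$-curve. So its coordinates and the origin
lie on the image of some $C_0$. All their lifts to $\tilde X_0$ then
lie on the image of $\tilde C_0$.\qed

\section{Differences of points}\label{differences}

In this section $A$ is a fixed Hodge generic variety of dimension $g$,
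and $L$ is a symmetric line bundle of class $\theta$. We show that
$\rho(A,m)$ is sublinear in $g$, and that $\phi(A,m)$ is bounded in
terms of $\rho(A,m)$. The first proof rests on differentiation of
sections, a method from the study of Seshadri constants \cite{EKL},
\cite{Na}.

\begin{proposition}\label{sublinear}
We have $\rho(A,m)\leq84\,m\,g^{3/4}$.
\end{proposition}

\proof For $y\in A$ put
$$
\|y\|=\sup\frac{\mult_zs-\mult_{z+y}s}{k},
$$
the supremum being over $z\in A$, $k\geq1$ and $0\neq s\in H^0(L^k)$.
Then $\|y+y'\|\leq\|y\|+\|y'\|$ and $\|-y\|=\|y\|$, and the sets
$\cN_t=\{y\,|\,\|y\|\leq t\}$ are Zariski closed. We claim that
\begin{equation}\label{ball}
\dim\cN_t\leq6t.
\end{equation}
Since $g!>(g/e)^g$, counting conditions gives a section with
$\mult_0s\geq kg/e$. So $\|y\|\geq g/e$ for some $y$. If $\cN_t$ has a
component of dimension $r\geq1$, then by property 3) the sum of
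$\lceil g/r\rceil$ copies of it is $A$. Hence $2gt/r\geq g/e$, which
gives \eqref{ball}.

Say that an ideal sheaf $\mathfrak a$ has {\it level} $k$ if
$\mathfrak a\otimes L^k$ is a quotient of an iterated extension of line
bundles in ${\rm Pic}^0(A)$. Such extensions are nef. Translates and
sums of ideals of level $k$ have level $k$, and levels add under
products. For $s\in H^0(L^k)$, let $\mathfrak a_l(s)$ be the ideal
generated by the local derivatives of $s$ of order at most $l$. It has
level $k$, because $\Omega^1_A$ is trivial and so the jet bundles of
$L^k$ are iterated extensions of $L^k$. Its order at $z$ is
$\max(\mult_zs-l,0)$.

Put $w=\lfloor2m\sqrt g\rfloor+1$ and $\kappa=\lceil g^{1/4}\rceil$.
Consider all pairs $(\mathfrak a,k)$ where $\mathfrak a$ has level $k$
and order at least $kw$ at $0$. Taking sums of powers, we find one
whose zero set is contained in the zero sets of all the others. Fix
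this pair. Its zero set lies in $\cN_w$. Indeed, let
$s\in H^0(L^{k'})$ with $l=\mult_zs-k'w\geq0$. The translate of
$\mathfrak a_l(s)$ by $z$ is one of the ideals considered, so
$\mult_{z+y}s>l$ for each zero $y$ of $\mathfrak a$.

Let $u:C\rightarrow A$ be the normalization of an $m$-curve and define
$\psi(x,x')=u(x)-u(x')$. We shall show that the image of $\psi$ lies in
a closed set of dimension at most $12(\kappa w+mg/\kappa)$ which does
not depend on $C$. This suffices, as $\kappa w\leq6mg^{3/4}$.

If $\psi$ maps a fiber of $C\times C$ into $\cN_w$, then its image lies
in $\cN_{2w}$ and we are done. Otherwise the ideal
$\psi^{-1}\mathfrak a\cdot\cO_{C\times C}$ is non-zero. Write its
divisorial part as $kN$. The $\QQ$-divisor $N$ contains no fiber, its
support maps into $\cN_w$, and it contains the diagonal with
coefficient at least $w$. Moreover $\psi^*\theta-N$ is nef, since a
nef bundle surjects onto $\psi^*L^k(-kN)$ outside finitely many
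points. Consider the equivalence relation on $C$ generated by the
support of $N$.

Suppose first that the class of a very general point has at least
$\kappa$ elements. Then there are distinct points
$x_1,\ldots,x_\kappa$ with $\|u(x_i)-u(x_1)\|\leq\kappa w$. Given
$0\neq s\in H^0(L^{k'})$ and $z\in A$, let $l$ be the least
multiplicity of $s$ along the curve $z+u(C)-u(x_1)$. The ideal
$\mathfrak a_l(s)$ cuts out a divisor on $C$, of degree at most $k'mg$
since it has level $k'$. Hence
$$
\kappa\,(\mult_zs-k'\kappa w-l)\leq k'mg.
$$
This shows $\|u(x)-u(x_1)\|\leq\kappa w+mg/\kappa$ for all $x\in C$,
and we conclude by \eqref{ball}.

Suppose now that the very general class has $d<\kappa$ elements. Then
the general classes are the fibers of a covering $f:C\rightarrow C'$
of degree $d$, and $N$ is supported on $C\times_{C'}C$. For a
$\QQ$-divisor $P$ on $C\times C$, let $|P|$ be the Hilbert-Schmidt norm
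of its action on $H^0(C,\omega_C)$. If $P$ has bidegree $(a,a')$, then
$P^2=2aa'-2|P|^2$ (cf.\ \cite{BL}, 11.5). The nef classes $\psi^*\theta$
and $\psi^*\theta-N$ have $a,a'\leq mg$, so their norms are at most
$mg$. Thus $|N|\leq2mg$. On $f^*H^0(C',\omega_{C'})$ the correspondence
$N$ acts as multiplication by its degree, which is at least $w$.
Therefore $g(C')\leq(2mg/w)^2<g$.

Since $A$ is simple, the sum of $u$ over a fiber of $f$ must be a
constant $c$. Join the points of a general fiber by a tree whose edges
lie in the support of $N$. Summing $u(x)-u(x')$ over the points $x'$ of
the fiber through $x$, we find
$$
d\,u(x)-c\in a_1\cN_w+\cdots+a_{d-1}\cN_w
$$
with integers $0\leq a_i\leq d$. So $d$ times the image of $\psi$ lies
in a fixed finite union of closed sets of dimension at most
$2\kappa\cdot6w$.\qed

\begin{lemma}\label{points}
Assume that $A$ contains an $m$-curve and that $\rho(A,m)\leq\rho$ for
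an integer $\rho$. Put $j=8m^2\rho$ and $d=\phi(A,m)+j+1$. Then
$d\leq j\rho$, and the set of $(x_1,\ldots,x_j)$ such that
$0,x_1,\ldots,x_j$ lie on an $m$-curve has dimension at least $d$.
\end{lemma}

\proof Let $T$ be a component of $\cC(A,m)$ of maximal dimension. It
is stable under translation. Let $Y_i\subset A^{i+1}$ be the
irreducible variety swept out by the tuples $(x_0,\ldots,x_i)$ on the
general members of $T$, and put $r_i=\dim Y_i-\dim Y_{i-1}$. This is
the transcendence degree of a generic $x_i$ over
$x_0,\ldots,x_{i-1}$. By symmetry,
$\rho\geq r_1\geq r_2\geq\cdots\geq1$.

Put $K=8m^2$ and suppose $r_i=\cdots=r_{i+K}=r\geq2$. Fix general
points $x_0,\ldots,x_{i-1}$ on a general member of $T$. Take the
irreducible family of members through these points which contains the
given one. It sweeps out a variety $Y$ of dimension $r$, and it has a
member through any $K+1$ general points of $Y$. For
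$\epsilon<(\theta^r\cdot Y/K)^{1/r}$ and large $k$, some non-zero
section of $L^k|_Y$ has multiplicity at least $k\epsilon$ at $K$
general points. Restricting it to a member through these points and
one more general point gives $mg\geq K\epsilon$. By property 2) we
obtain $mg\geq K^{1-1/r}g/e\geq\sqrt8\,mg/e$, which is false.

Hence $r_j=1$. This means that a general member of $T$ is determined
up to finitely many choices by $j$ general points on it. Therefore
$\dim Y_j=\dim T+j+1=g+d$, while $\dim Y_j\leq g+j\rho$. Translating
$x_0$ to the origin gives the last assertion.\qed

\section{A uniform bound}\label{uniform}

We now show that $\rho$ is bounded independently of $g$ in families
with about $3g$ moduli. The reason is that Lemma \ref{limit}\,ii)
restricts the ways in which a curve can move. The stratification in
the proof below follows the idea of Diaz \cite{Di} and Looijenga
\cite{Lo} for complete families of smooth curves.

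Fix $m$ and a pair $(B,b)$ such that $\ZZ b$ is Zariski dense in $B$.
Let $q:B\rightarrow B_1$ be a simple quotient of dimension $n_1\geq2$
with connected kernel, and assume that $B_1$ is not an isogeny factor
of the kernel. Let $u:C\rightarrow B$ be a map from a smooth connected
curve with $qu$ non-constant. Then $u_*u^*$ induces an isogeny of
$B_1$. Its analytic representation is a positive Hermitian operator
with trace $\deg u^*\theta_1$ and determinant at least $1$. So
$\deg u^*\theta_1\geq n_1$. We call the positive integer
$\lfloor\deg u^*\theta_1/n_1\rfloor$ the {\it weight} of $u$.

\begin{definition}
A map $u$ as above is {\it admissible} if
$u^*P_b\simeq\cO_C(\sum\nu_ip_i)$ for distinct points $p_i$ and
non-zero integers $\nu_i$ with $\sum_{\nu_i>0}\nu_i\leq m$. Its
{\it cycle} is the $1$-cycle $(qu)_*C$ on $B_1$.
\end{definition}

There are at most $2m$ points $p_i$. There is at least one, because
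the density of $\ZZ b$ makes $u^*P_b$ non-trivial.

We say that a translation invariant set of non-zero effective
$1$-cycles on $B_1$ has at most $f$ {\it parameters} if its dimension
in the Chow variety is at most $n_1+f$. As stabilizers are finite, the
members through the origin then form a set of dimension at most $f+1$.
Given $r$ such sets with $f_1,\ldots,f_r$ parameters, the sums of one
cycle from each which have connected support have at most
$\sum(f_i+2)-2$ parameters.

\begin{proposition}\label{diaz}
The cycles of the admissible maps of weight at most $k$ have at most
$(4m+2)(2k-1)-2$ parameters.
\end{proposition}

\proof Let $f(k,N)\geq0$ be the number of parameters of the cycles of
those maps for which the points $qu(p_i)$ take at most $N$ distinct
values. Put $f(k,0)=0$ and $f(k)=f(k,2m)$. Let $f^*$ be the maximum of
$\sum_{i=1}^r(f(k_i)+2)-2$ over $r\geq2$ and positive $k_i$ with
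$\sum k_i\leq k$, and let $f^*=0$ if $k=1$. We shall prove
\begin{equation}\label{step}
f(k,N)\leq2+M,\qquad M=\max\bigl(f(k,N-1),f^*\bigr).
\end{equation}
This gives $f(k)\leq4m+f^*$, and the proposition follows by induction
on $k$.

Translate so that $qu(p_1)=0$. The pointed maps in question form
countably many irreducible locally closed subsets $T$ of moduli spaces
of stable maps to $B$. We may assume that the $\nu_i$, and the
coincidences among the $qu(p_i)$, are constant on $T$. Let
$\overline T$ be the normalization of the closure of $T$. It is
projective and has a cycle map $c$ to the Chow variety of $B_1$. We
must show $\dim c(\overline T)\leq2+M$.

We first examine an arbitrary point of $\overline T$. Write it as the
limit of a one-parameter family in $T$. Take a regular semistable
model with smooth components $C_v$ in the central fiber and disjoint
sections $p_i$. On it $u^*P_b$ has a meromorphic section with divisor
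$\sum\nu_ip_i+\sum h_vC_v$. As in Lemma \ref{limit} we get a section
$s_v$ on each $C_v$. It has order $\nu_i$ at a marked point $p_i$ and
order $h_w-h_v$ at a node joining $C_v$ to $C_w$. Now add up the
degrees, all zero, on the components with $h_w>h_v$. This shows that
the zeros of $s_v$ at nodes number at most the sum of the $\nu_i$ on
those components. So $s_v$ has at most $m$ zeros, and every component
not contracted by $qu$ is admissible.

Furthermore, a zero or pole of $s_v$ at a node starts a chain of
components along which $h$ is strictly monotone, and which ends at a
marked point. So if $C_v$ is the only component not contracted by
$qu$, then the images in $B_1$ of the zeros and poles of $s_v$ are
among the $qu(p_i)$.

Let $T_0\subset\overline T$ be the closed set where at least two
components are not contracted by $qu$, or where a new coincidence
among the $qu(p_i)$ occurs. By what we have just seen, the cycles in
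$c(T_0)$ belong to a set with at most $M$ parameters. They pass
through the origin, so $\dim c(T_0)\leq M+1$.

Suppose $\dim c(\overline T)\geq M+3$. A general complete intersection
curve in $c(\overline T)$ avoids $c(T_0)$. Lift it to a complete curve
in $\overline T$ which meets $T$. After a base change we get a smooth
projective semistable surface $\pi:X\rightarrow\Lambda$ with sections
$p_i$ and a map $u:X\rightarrow B$. Each fiber has exactly one
component not contracted by $qu$, and the cycles of the fibers are not
constant. We can therefore write
$$
u^*P_b\simeq\cO_X(E+\pi^*\mathfrak d),\qquad E=\sum\nu_ip_i+E',
$$
with $E'$ supported on components of fibers contracted by $qu$. Since
$P_b$ is numerically trivial, $E^2=0$.

Split $E=\sum E_a$ according to the connected components of its
support. If $E_a$ contains no section, then it lies in a fiber and
$E_a^2\leq0$. If it contains $p_i$, then every section $p_l$ in it
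satisfies $qup_l=qup_i$, because we have avoided $T_0$. So $E_a$ is
contracted by the non-constant map $qu-qup_i\pi$, and $E_a^2\leq0$ by
the Hodge index theorem. For $i=1$ this map is $qu$. Its image is a
surface, since the cycles vary. Hence the part $E_a$ containing $p_1$
has $E_a^2<0$. This contradicts $E^2=0$ and proves \eqref{step}.\qed

\begin{corollary}\label{bounded}
Let $Z\subset\cA_g$ be Hodge generic with $\dim Z\geq3g-3-\delta$,
where $\delta\geq0$ is an integer with $8m^2(\delta+1)\leq g-1$. Then
$\rho(Z,m)<8m^2$.
\end{corollary}

\proof Take a very general point $(B,b)$ of the divisor of Proposition
\ref{divisor}. By Lemma \ref{converse}(2), $B$ has a simple quotient
$B_1$ of multiplicity one and of dimension
$n_1\geq(g-1)/(\delta+1)\geq8m^2$. So the assumptions of this section
hold.

Let $\Gamma=\Gamma_0+\ZZ b$ be a limit of $m$-curves. By Lemma
\ref{limit}, the curve $q(\Gamma_0)$ is connected and is the support
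of a sum of cycles of admissible maps. Their weights add up to at most
$m$, as $\theta_1\cdot m\gamma_B=mn_1$. By Proposition \ref{diaz}, such
sums have at most $(4m+2)(2m-1)-2=8m^2-4$ parameters. If
$0,y\in\Gamma$, then $q(y)\in q(\Gamma_0)-q(\Gamma_0)+\ZZ q(b)$. So
these points $q(y)$ form a set of dimension at most $8m^2-2$. Now
apply Lemma \ref{special} with $j=1$ and $d=8m^2$.\qed

\section{The number of moduli}\label{count}

We can now carry out the induction. Fix $m$ and put $g_0=(700m^3)^4$.
Then for all $n\geq g_0$ we have
\begin{equation}\label{large}
8m^2(84mn^{3/4}+1)\leq n-1\qquad\text{and}\qquad512m^6\leq n.
\end{equation}
For a Hodge generic $Z\subset\cA_g$ we write
$\varepsilon(Z)=\dim Z-3g$ and $\phi(Z)=\phi(Z,\mu(Z))$. Note that
$\phi(Z)\geq0$.

\begin{proposition}\label{induction}
Let $Z\subset\cA_g$ be Hodge generic with $g>g_0$, $\mu(Z)\leq m$ and
$\varepsilon(Z)\geq0$. Then there is a Hodge generic
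$Z'\subset\cA_{g-1}$ such that:
\begin{itemize}
\item[i)] $\mu(Z')\leq\mu(Z)$ and
$\varepsilon(Z)\leq\varepsilon(Z')+8m^2$;
\item[ii)] $\phi(Z)$ and $\phi(Z')$ are at most $512m^6$;
\item[iii)] if $\mu(Z')=\mu(Z)$, then
$\varepsilon(Z)+\phi(Z)\leq\varepsilon(Z')+\phi(Z')$.
\end{itemize}
\end{proposition}

\proof Write $n=g-1$ and $\mu=\mu(Z)$. Take $D$ and $Z'$ from
Proposition \ref{divisor} with $\delta=0$. Let $B\in Z'$ be very
general, and let $F\subset B$ be a component of the set of $b$ with
$(B,b)\in D$. Its dimension is $\beta=\dim Z-1-\dim Z'$, so
\begin{equation}\label{excess}
\varepsilon(Z)=\varepsilon(Z')+\beta-2.
\end{equation}

Apply Lemma \ref{limit} to $\mu$-curves at each point $(B,b)$ with
$b\in F$. As $B$ is Hodge generic, the $u_i(C_i)$ are $m_i$-curves with
$\sum m_i\leq\mu$. Hence $\mu(Z')\leq\mu$. Part iii) of that lemma
gives
\begin{equation}\label{beta}
\beta\leq\max\Bigl\{\,\sum\rho(Z',m_i)\ \Big|\ \sum m_i\leq m\Bigr\},
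\end{equation}
where only those $m_i$ occur for which $B$ has an $m_i$-curve. By
Proposition \ref{sublinear} we get $\beta\leq84mn^{3/4}$. Also
$\dim Z'\geq3n-3-\beta$. So by \eqref{large}, Corollary \ref{bounded}
applies to $Z'$ with $\delta=\beta$, and it applies to $Z$ with
$\delta=0$. Thus $\rho(Z',m')$ and $\rho(Z,m')$ are less than $8m'^2$
for all $m'\leq m$. Now \eqref{beta} improves to $\beta\leq8m^2$, which
proves i). Lemma \ref{points} gives ii).

Assume $\mu(Z')=\mu$. By Lemma \ref{limit}, every limit of $\mu$-curves
at $(B,b)$ then has the form $C+\ZZ b$, where $C$ is a single
$\mu$-curve and $kb\in C-C$ for some $k\geq1$. Consider the sets
$$
I_k=\{(C,b)\in\cC(B,\mu)\times F\ |\ kb\in C-C\}.
$$
Projecting to the first factor shows $\dim I_k\leq n+\phi(Z')+2$. So
for very general $b\in F$, the fibers of all $I_k$ over $b$ have
dimension at most $n+\phi(Z')+2-\beta$. These fibers are stable under
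translation of $C$. Hence the tuples $(y_1,\ldots,y_j)$ such that
$0,y_1,\ldots,y_j$ lie on a limit of $\mu$-curves form a set of
dimension at most
$$
\phi(Z')+2-\beta+j+1.
$$
Take $j=64\mu^4$ and $d=\phi(Z)+j+1$. Lemma \ref{points} shows that
$d\leq512\mu^6\leq n$, and that the hypothesis of Lemma \ref{special}
holds with $B_1=B$. So our set of tuples contains a variety of
dimension $d$. Therefore $\phi(Z)\leq\phi(Z')+2-\beta$, and iii)
follows from \eqref{excess}.\qed

\begin{theorem}\label{main}
Let $Z\subset\cA_g$ be a Hodge generic irreducible subvariety whose
very general member $A$ carries an effective $1$-cycle of class
$m\gamma_A$. Then
$$
\dim Z\leq3g+c(m),\qquad c(m)=(700m^3)^8.
$$
\end{theorem}

\proof We have $\mu(Z)\leq m$. If $g\leq g_0$ or $\varepsilon(Z)<0$,
then $\varepsilon(Z)\leq g_0^2/2$ and we are done. Otherwise apply
Proposition \ref{induction} repeatedly, until one of these two
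conditions holds. For the last variety in the chain,
$\varepsilon+\phi\leq g_0^2/2+512m^6$. At a step where $\mu$ is
unchanged, $\varepsilon+\phi$ does not decrease. There are at most
$m-1$ other steps, and at each of them it decreases by at most
$8m^2+512m^6$. Hence
$\varepsilon(Z)\leq g_0^2/2+520m^7\leq g_0^2=c(m)$.\qed

\begin{corollary}\label{maincor}
For all $g\geq2$ and $m\geq1$ we have $3g-3\leq d(g,m)\leq3g+c(m)$. In
particular $d(g,m)/g\rightarrow3$ as $g\rightarrow\infty$, for every
exponent $m$.
\end{corollary}

\proof As noted in section \ref{generic}, every point in the closure
of the Prym-Tyurin locus carries an effective cycle of class
$m\gamma_A$. Apply Theorem \ref{main} and Example \ref{lower}.\qed\\

\noindent\textbf{Remarks.} Some genericity hypothesis is needed in
Theorem \ref{main}. By \cite{ADFIO}, a product of $k$ principally
polarized abelian sixfolds carries an effective cycle of class
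$6\gamma_A$. These products have dimension $g=6k$ and depend on $7g/2$
moduli. We say nothing about the components of the Prym-Tyurin locus
which lie in proper special subvarieties.

We have not tried to optimize $c(m)$. It cannot be chosen independent
of $m$, since every principally polarized abelian variety is a
Prym-Tyurin variety of an exponent depending only on its dimension
(\cite{BL}, 12.2.4).\\

\noindent\textbf{Comparison with known families.} The coverings
associated to the Schl\"afli graph in \cite{Ka} and \cite{Sa} have
$2g+12$ branch points and give Prym-Tyurin varieties of exponent $6$
with at most $2g+9$ moduli. For $g=6$ this number is attained
\cite{ADFIO} and equals $3g+3$, but for $g\geq10$ it is smaller than
$3g$. The quotients of Jacobians and Prym varieties studied in
\cite{We} and \cite{JSZ} do not exceed $3g$ moduli for large $g$
either. This suggests that $d(g,m)\leq3g$ once $g$ is large with
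respect to $m$. Our argument does not prove this, because we only have
a rough bound for the steps at which the exponent drops.

\end{document}
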